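\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,braket,booktabs,hyperref}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ns}{N_{\mathrm{state}}}
\newcommand{\Ni}{N_{\mathrm{iso}}}
\newcommand{\Nb}{N_{\mathrm{BE}}}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\title{Optimal Leading C-NOT Counts for State Preparation and Block Encoding via Coarse-to-Fine Synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
State preparation and block encoding load vectors and matrices into a quantum computer. Their worst-case C-NOT counts have been known only up to a constant factor. We determine the leading constants. For an arbitrary $n$-qubit state, we lower the leading term $(11/12)\times2^n$ of Li, Zhang and Zhang (2026) to $(1/2)\times2^n$, without ancillas. For the single-ancilla block encoding of a $2^{n-1}\times2^{n-1}$ matrix normalized by its spectral norm, we lower $(11/48)\times4^n$ to $(1/8)\times4^n$, and we obtain $K(2^n-K)/2$ for every rank $K$. These results rest on an exact, ancilla-free synthesis of every $n$-qubit unitary with leading term $(1/4)\times4^n$. Each count meets its parameter-counting lower bound up to a factor $1+\mathcal O(\log n/n)$. The method first approximates a quantum multiplexor at negligible cost, by packing many rough phases into each rotation angle. It then removes the error exactly with a circuit that carries almost four parameters per C-NOT. The improvement is asymptotic and does not change the best counts for small $n$.
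\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{quantum} algorithm that works on classical data needs circuits that load the data. A vector is usually loaded as the amplitudes of a state, and a matrix as a block of a unitary~\cite{GSLW}. For unstructured data these circuits have exponential size, and they can cost more than the rest of the algorithm.

The standard measure of this cost is the number of C-NOT gates, with single-qubit gates free. Each C-NOT adds at most four real parameters to a circuit~\cite{SMB}, so a family of targets with $D$ parameters needs about $D/4$ C-NOTs. This article shows that $(1+o(1))D/4$ C-NOTs suffice for states, unitaries, isometries, and block encodings of any rank.

\subsection{Related work}

Shende, Markov and Bullock~\cite{SMB} proved in 2004 that almost every $n$-qubit unitary needs at least $(4^n-3n-1)/4$ C-NOTs. The quantum Shannon decomposition (QSD)~\cite{SBM} has leading term $\frac{23}{48}4^n$, and the Block-ZXZ method of Krol and Al-Ars~\cite{KA} has $\frac{11}{24}4^n$.

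Plesch and Brukner~\cite{PB} reduced state preparation to unitary synthesis through the Schmidt decomposition. They obtained $\frac{23}{24}2^n$ for even $n$, against a lower bound of about $\frac122^n$. Iten et al.~\cite{Iten} treated odd $n$ and general isometries. Li, Zhang and Zhang~\cite{LZZ} reached $\frac{11}{12}2^n$. They also gave a single-ancilla block encoding with leading term $\frac{11}{48}4^n$, or $(2^{\lceil\log_2K\rceil}+\frac{11}{12})2^n$ for rank $K$, and left open the gaps to the lower-bound constants $\frac12$ and $\frac18$. Through these reductions, a constant $c$ for unitaries gives $2c$ for states and $c/2$ for block encodings.

The constant $c$ has been lowered since. Kang and Oh~\cite{KO} proved $c\le\frac{85}{192}$. Under a conjecture they obtain $\frac{41}{96}$, with a refinement that can reach at best $\frac5{12}$. Dong and Fan proved that 14 C-NOTs suffice on three qubits; see \cite[Theorem~2]{YZLX}, where the result is reproved and extended. Starting the Block-ZXZ recurrence $N_u(n)\le4N_u(n-1)+3\cdot2^{n-1}-2$ from this value gives $c\le\frac{19}{48}$. Table~\ref{tab:constants} collects these constants.

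Numerical searches come close to the lower bound on a few qubits~\cite{MS,RZ}, but give no guarantee for general $n$. Flag decompositions~\cite{Flag} attain the optimal number of rotation parameters, though not of C-NOTs. Berry et al.~\cite{BRSL} approximate any unitary to fixed accuracy with $\mathcal O(4^n/n)$ operations, using adaptive circuits on $\mathcal O(2^n)$ qubits. We know of no earlier proof that $c=\frac14$ is attainable.

\begin{table}[t]
\centering
\caption{Leading C-NOT constants. For earlier methods, the last two columns are the values $2c$ and $c/2$ given by the reductions of \cite{PB,Iten,LZZ}.}
\label{tab:constants}
\footnotesize
\setlength{\tabcolsep}{3pt}
\begin{tabular}{lccc}
\toprule
Method & Unitary & State & Block enc.\\
 & $(\times4^n)$ & $(\times2^n)$ & $(\times4^n)$\\
\midrule
QSD \cite{SBM} & $23/48$ & $23/24$ & $23/96$\\
Block-ZXZ \cite{KA}, Li et al.\ \cite{LZZ} & $11/24$ & $11/12$ & $11/48$\\
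Kang--Oh, proved \cite{KO} & $85/192$ & $85/96$ & $85/384$\\
Kang--Oh, conjectural \cite{KO} & $41/96$ & $41/48$ & $41/192$\\
\cite{KA} with 14-C-NOT base \cite{YZLX} & $19/48$ & $19/24$ & $19/96$\\
\textbf{This article} & $\mathbf{1/4}$ & $\mathbf{1/2}$ & $\mathbf{1/8}$\\
\midrule
Lower bound & $1/4$ & $1/2$ & $1/8$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Contribution}

Put $\eta_n=(\log n)/n$ for $n\ge2$. The counts below are worst-case counts for exact synthesis, as defined in Section~\ref{sec:prelim}. All constants in $\mathcal O(\cdot)$ are absolute, and in particular independent of $K$.

\subsubsection{State Preparation, Unitaries and Isometries}
The first result settles the leading term for any number of prescribed columns.

\begin{theorem}\label{thm:main}
Let $1\le K\le2^n$ and $D=K(2^{n+1}-K)$. The number of C-NOTs needed for $2^n\times K$ isometries satisfies
\[
\tfrac14(D-3n-1)\le\Ni(K,n)\le\left(\tfrac14+\mathcal O(\eta_n)\right)D .
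\]
In particular,
\begin{align*}
\Ns(n)&=\left(\tfrac12+\mathcal O(\eta_n)\right)2^n,\\
N_u(n)&=\left(\tfrac14+\mathcal O(\eta_n)\right)4^n.
\end{align*}
\end{theorem}

\subsubsection{Block Encoding with the Optimal Normalization Factor}
The second result closes the gap for general matrices.

\begin{theorem}\label{thm:full}
Every nonzero $A\in\mathbb C^{2^{n-1}\times2^{n-1}}$ has a single-ancilla block encoding with normalization factor $\|A\|_2$ and at most $(\frac18+\mathcal O(\eta_n))4^n$ C-NOTs. The constant $\frac18$ cannot be lowered.
\end{theorem}

\subsubsection{Block Encoding of Low-rank Matrices}
The third result, Theorem~\ref{thm:rank}, shows that the optimal count for rank $K$ is $(\frac12+\mathcal O(\eta_n))K(2^n-K)$. For fixed $K$, this is less than half the leading term in~\cite{LZZ}.

The new step behind all three results is a two-stage synthesis of multiplexors, which draws on the following earlier ideas.
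\begin{itemize}
\item The \emph{coarse stage} adapts the detecting matrices of the coin-weighing problem~\cite{Lind,CM}, in the Fourier form of Bshouty~\cite{Bsh}, to real phases modulo $2\pi$. It saves a factor of nearly $n$, as Lupanov's method~\cite{Lup} does for Boolean circuits and \cite{BRSL} does with ancillas.
\item The \emph{fine stage} runs the Gray-code construction of~\cite{Mott} over perfect matchings instead of single gates. Reaching Pauli rotations by a walk through Clifford frames is a known compilation technique~\cite{Schmitz}. Recovering a sum as the linear term of an ordered product is the idea of product formulas, and is also used in~\cite{BRSL}. Here we invert the product exactly.
\end{itemize}
The reduction from block encoding to two isometries is that of~\cite{LZZ}.

We have not optimized the lower-order terms. Our explicit bound~\eqref{eq:explicit} falls below $\frac{19}{48}$ only when $n$ is in the tens of thousands. The theorems thus identify the asymptotic complexity, while the earlier circuits remain preferable at sizes that can be compiled.

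\subsection{Organization}
Section~\ref{sec:prelim} fixes the model and lists the known results that we use. Section~\ref{sec:state} develops the synthesis method and proves Theorem~\ref{thm:main}. Section~\ref{sec:be} treats block encoding, and Section~\ref{sec:end} concludes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definition}
A circuit consists of arbitrary $\mathrm U(2)$ gates and C-NOTs between any two qubits. There are no measurements. The \emph{cost} of an $n$-qubit unitary is the least number of C-NOTs in an $n$-qubit circuit equal to it. A controlled-$Z$ (CZ) gate has cost one.

\begin{definition}
$\Ni(K,n)$ is the least $g$ such that every $V\in\mathbb C^{2^n\times K}$ with $V^\dagger V=I$ forms the first $K$ columns of an $n$-qubit unitary of cost at most $g$. We set $\Ns(n)=\Ni(1,n)$ and $N_u(n)=\Ni(2^n,n)$.
\end{definition}

\begin{definition}
An $n$-qubit unitary is an $(\alpha,1)$-block-encoding of $A\in\mathbb C^{2^{n-1}\times2^{n-1}}$ if its upper-left block is $A/\alpha$~\cite{GSLW}. $\Nb(K,n-1)$ is the least $g$ such that every such $A$ of rank $K$ has a $(\|A\|_2,1)$-block-encoding of cost at most $g$.
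\end{definition}

\subsection{Notation}
Logarithms have base two. The spectral and Frobenius norms are $\|\cdot\|_2$ and $\|\cdot\|_F$, and $X,Y,Z$ are the Pauli matrices. A \emph{multiplexor} with $m$ select qubits and $k$ target qubits is a unitary
\[
\bigoplus_xV(x)=\sum_{x\in\{0,1\}^m}\ket x\!\bra x\otimes V(x),
\]
where $V(x)\in\mathrm U(d)$ and $d=2^k$. For a matrix-valued function of $x$, we write $\|V\|_*=\max_x\|V(x)\|_F$. A \emph{uniformly controlled rotation} (UCR) is a multiplexor $\bigoplus_xe^{i\varphi(x)P}$ with $P\in\{Y,Z\}$. Any qubit may serve as its target.

\begin{lemma}[Standard constructions]\label{lem:known}
\mbox{}
\begin{enumerate}
\item[(a)] A UCR with $m\ge1$ select qubits has a circuit of fixed layout with $2^m$ C-NOTs and $2^m$ rotations about its axis. An $m$-qubit diagonal unitary costs at most $2^m$~\cite{Mott,SBM}.
\item[(b)] A multiplexor with one select qubit and $k$ targets is a product of two unitaries on the targets and one UCR with $k$ select qubits~\cite{SBM}.
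\item[(c)] Every unitary of even dimension has a cosine--sine decomposition
\[
(A_0\oplus A_1)\begin{bmatrix}C&-S\\S&C\end{bmatrix}(B_0\oplus B_1),
\]
with $A_i,B_i$ unitary, $C,S$ real diagonal, and $C^2+S^2=I$. On qubits, the middle factor is a UCR~\cite{Mott,SBM}.
\item[(d)] For $T\in\mathrm{GL}_k(\mathbb F_2)$, the map $\ket z\mapsto\ket{Tz}$ costs at most $k^2$, by Gaussian elimination.
\item[(e)] A multi-controlled NOT on $n$ qubits costs $\mathcal O(n^2)$~\cite{Bar}.
\item[(f)] $\Ni(K,n)=\mathcal O(K2^n)$, by the column-by-column decomposition~\cite{Iten}.
\end{enumerate}
\end{lemma}

\begin{lemma}[Parameter count~\cite{SMB}]\label{lem:count}
The $n$-qubit unitaries of cost at most $g$ lie in a finite union of smooth images of $\mathbb R^{4g+3n+1}$.
\end{lemma}
The last of these parameters is the global phase.

\section{State Preparation via Coarse-to-Fine Synthesis}\label{sec:state}

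We first recall the lower bound that the construction has to meet. The argument is the usual one~\cite{SMB,Iten}.

\begin{lemma}\label{lem:lower}
$4\Ni(K,n)+3n+1\ge K(2^{n+1}-K)$.
\end{lemma}
\begin{proof}
The $2^n\times K$ isometries form a manifold of real dimension $K(2^{n+1}-K)$. Smooth maps do not increase Hausdorff dimension, so the claim follows from Lemma~\ref{lem:count}.
\end{proof}

To meet this bound, almost every C-NOT must carry four useful parameters. We construct a circuit with this property and show that it reaches every multiplexor close to the identity. A much cheaper circuit brings an arbitrary multiplexor into that neighborhood. The whole method is as follows.
\begin{itemize}
\item \textbf{Step 1.} Reduce the state or isometry to unitaries on fewer qubits, by reshaping and block elimination.
\item \textbf{Step 2.} Split each unitary into multiplexors with $\mathcal O(\log n)$ target qubits.
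\item \textbf{Step 3.} Approximate each multiplexor to inverse-polynomial accuracy (the coarse stage).
\item \textbf{Step 4.} Implement the remaining multiplexor exactly (the fine stage).
\end{itemize}
Only Step~4 contributes to the leading term. Subsections~\ref{sub:coarse} and~\ref{sub:fine} give Steps~3 and~4. Subsections~\ref{sub:unitary} and~\ref{sub:iso} then give Steps~2 and~1.

\subsection{The Coarse Stage}\label{sub:coarse}

\subsubsection{Packing Many Phases into Few Angles}
The next lemma shows that $2^p$ real angles can set about $p2^{p-1}/b$ phases to $b$ bits each.

\begin{lemma}\label{lem:pack}
For integers $p,b\ge1$ there is a matrix $M\in\{\pm1\}^{r\times2^p}$, with $r\ge p2^{p-1}/b$, that has the following property. For every $\varphi\in\mathbb R^r$ there is $\theta\in\mathbb R^{2^p}$ such that each entry of $M\theta-\varphi$ is within $\pi2^{-b}$ of $2\pi\mathbb Z$.
\end{lemma}
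\begin{proof}
Index the columns by $y\in\{0,1\}^p$. Index the rows by pairs $(S,j)$, where $\emptyset\ne S\subseteq\{1,\dots,p\}$ and $j$ is an integer with $0\le jb<|S|$. The number of rows is $\sum_S\lceil|S|/b\rceil\ge p2^{p-1}/b$.

Let $\chi_S(y)=(-1)^{\sum_{i\in S}y_i}$. Choose a $\pm1$-valued function $g_{S,j}(y)$ that depends only on the bits in $S$ and equals $+1$ on exactly $2^{|S|-1}+2^{|S|-1-jb}$ of their $2^{|S|}$ settings. Its mean is $2^{-jb}$. Put
\[
M_{(S,j),y}=\chi_S(y)g_{S,j}(y),\qquad
\theta_y=2^{-p}\sum_{T\ne\emptyset}\xi_T\chi_T(y),
\]
with real numbers $\xi_T$ to be chosen. Row $(S,j)$ depends only on the bits in $S$, so it is orthogonal to $\chi_T$ unless $T\subseteq S$. Hence
\[
(M\theta)_{S,j}=2^{-jb}\xi_S+\sum_{\emptyset\ne T\subsetneq S}c_{S,j,T}\,\xi_T
\]
for some constants $c_{S,j,T}$.

Choose the $\xi_S$ in order of increasing $|S|$. When $S$ is reached, the sums on the right are already fixed. We therefore need $2^{-jb}\xi_S$ to be within $\pi2^{-b}$ of a prescribed value $\psi_j$ modulo $2\pi$, for each admissible $j$.

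Start with $\xi_S=\psi_0$. For $j=1,2,\dots$ in turn, add an integer multiple of $2\pi2^{(j-1)b}$ to $\xi_S$. This leaves $2^{-j'b}\xi_S$ unchanged modulo $2\pi$ for all $j'<j$. It shifts $2^{-jb}\xi_S$ by an arbitrary multiple of $2\pi2^{-b}$, so a suitable choice meets the $j$th requirement.
\end{proof}

\subsubsection{Approximating a Uniformly Controlled Rotation}
We let half of the select qubits choose a row of $M$ and the other half choose the angles.

\begin{lemma}\label{lem:ucr}
Let $m\ge2$ and $b\ge1$ be integers. Every UCR with $m$ select qubits is within spectral distance $\pi2^{-b}$ of a UCR, with the same target and axis, of cost at most $72b2^m/m$.
\end{lemma}
\begin{proof}
After a change of basis on the target, the UCR is $\bigoplus_xe^{i\varphi(x)Z}$. Let $\mu=\lfloor m/2\rfloor\ge m/3$, and write $x=(u,v)$ with $u\in\{0,1\}^\mu$.

Let $p$ be the least positive integer with $p2^{p-1}\ge b2^\mu$. Since $p\le2^{p-1}$, we have $p-1\ge\mu/2$. Minimality gives $(p-1)2^{p-2}<b2^\mu$, and so
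\begin{equation}\label{eq:p}
2^p<8b2^\mu/\mu\le24b2^\mu/m.
\end{equation}
Keep $2^\mu$ rows of the matrix in Lemma~\ref{lem:pack} and label them by $u$. Apply that lemma separately for each $v$. This gives angles $\theta_y(v)$ such that
\[
\varphi'(u,v)=\sum_yM_{u,y}\,\theta_y(v)
\]
is within $\pi2^{-b}$ of $\varphi(u,v)$ modulo $2\pi$.

Let $Q_y$ be the UCR that applies $e^{i\theta_y(v)Z}$, selected by $v$ alone. Let $F_y$ be the UCR, selected by $u$ alone, that applies $I$ if $M_{u,y}=1$ and $e^{i\pi Y/2}=iY$ otherwise. Since $YZY=-Z$,
\[
\prod_yF_yQ_yF_y^\dagger=\bigoplus_{u,v}e^{i\varphi'(u,v)Z}.
\]
The left side costs at most $2^p(2^{m-\mu}+2\cdot2^\mu)\le3\cdot2^{p+m-\mu}$. Now use~\eqref{eq:p}.
\end{proof}

\subsubsection{Approximating a Multiplexor}
A general multiplexor is handled one rotation at a time.

\begin{lemma}\label{lem:coarse}
Let $m\ge2$ and $b\ge1$ be integers. For every $V:\{0,1\}^m\to\mathrm U(d)$ there is $V':\{0,1\}^m\to\mathrm U(d)$ such that $\|V-V'\|_*\le5d^{5/2}2^{-b}$ and $\bigoplus_xV'(x)$ costs at most
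\[
108\,b\,d^22^m/m+2^m+d^2 .
\]
\end{lemma}
\begin{proof}
Apply parts (c), (b) and (a) of Lemma~\ref{lem:known} recursively, and use Euler angles on single qubits. This is the unoptimized QSD. It writes every $k$-qubit unitary as a phase times a circuit of one fixed layout. The layout has $\frac34d^2-\frac32d$ C-NOTs and $\frac32(d^2-d)$ rotations about $Y$ or $Z$.

Use this layout for every $V(x)$. Its C-NOTs do not depend on $x$, and the phases form a diagonal unitary on the select qubits. Together they cost at most $d^2+2^m$. Each rotation becomes a UCR with $m$ select qubits, which we replace using Lemma~\ref{lem:ucr}. The result is a multiplexor of the stated cost. Errors in a product of unitaries at most add, so
\[
\|V(x)-V'(x)\|_F\le\sqrt d\cdot\tfrac32d^2\cdot\pi2^{-b}\le5d^{5/2}2^{-b}.\qedhere
\]
\end{proof}

\subsection{The Fine Stage}\label{sub:fine}

From now on, $k\ge2$ is even. The $d^2$ Pauli strings in $\{I,X,Y,Z\}^{\otimes k}$ form a real basis of the Hermitian $d\times d$ matrices. Given an ordering $P_1,\dots,P_{d^2}$ of them, define
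\[
G(h)=e^{ih_1P_1}\cdots e^{ih_{d^2}P_{d^2}}\quad\text{for }h=\sum_ah_aP_a .
\]

\subsubsection{Four Pauli Rotations per C-NOT}
On two qubits, conjugation by one CZ turns $X_1,Y_1,X_2,Y_2$ into the four new strings $X_1Z_2,Y_1Z_2,Z_1X_2,Z_1Y_2$. The next lemma sustains this rate over almost all strings.

\begin{lemma}\label{lem:sweep}
There is an ordering of the Pauli strings such that, for every Hermitian $h$, both $G(h)$ and $G(h)\oplus G(-h)$ cost at most $d^2/4+6kd$.
\end{lemma}
\begin{proof}
The \emph{$X$-part} of a string is the vector in $\mathbb F_2^k$ that marks its factors $X$ and $Y$. We first treat the $kd$ strings whose $X$-part is a unit vector $e_v$. They are $X_vZ_S$ and $Y_vZ_S$, where $v\notin S$ and $Z_S=\prod_{u\in S}Z_u$.

As $k$ is even, the complete graph on the $k$ qubits splits into $k-1$ perfect matchings. For $t\in\{0,1\}^{k-1}$, let $C_t$ be the product of the CZ gates on the edges of all matchings $l$ with $t_l=1$. Then $C_tC_{t'}=C_{t\oplus t'}$, and
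\[
C_tX_vC_t=X_vZ_{S(t,v)},\qquad C_tY_vC_t=Y_vZ_{S(t,v)},
\]
where $S(t,v)$ is the set of partners of $v$ in those matchings. For each $v$, the map $t\mapsto S(t,v)$ is a bijection onto the subsets of the other $k-1$ qubits.

Let $t$ run through a cyclic Gray code starting at $0$, and consider
\begin{equation}\label{eq:sweep}
\prod_tC_t\Bigl(\prod_{v=1}^ke^{i\alpha_{t,v}X_v}e^{i\beta_{t,v}Y_v}\Bigr)C_t .
\end{equation}
This is a product of rotations with independent angles, one about each of the $kd$ strings. The first $C_t$ is the identity. Each adjacent pair $C_tC_{t'}$ is a single matching, and so is the last $C_t$. Thus \eqref{eq:sweep} costs at most $2^{k-1}\cdot k/2=kd/4$.

The operator $Z^{\otimes k}$ anticommutes with all of these strings. Place a CZ from the select qubit to each target, both before and after~\eqref{eq:sweep}. These $2k$ gates negate every angle exactly when the select qubit is $1$.

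Next conjugate the circuit by $\ket z\mapsto\ket{Tz}$, where $T\in\mathrm{GL}_k(\mathbb F_2)$. This adds at most $2k^2$ C-NOTs. Up to signs, which we absorb into the angles, it maps the strings with $X$-part $e_v$ bijectively to those with $X$-part $Te_v$. So all strings whose $X$-part belongs to a given basis of $\mathbb F_2^k$ are handled at cost $kd/4+2k+2k^2$.

Identify $\mathbb F_2^k$ with the field $\mathbb F_d$, and let $\gamma$ generate its multiplicative group. Each set $\gamma^{jk}\{1,\gamma,\dots,\gamma^{k-1}\}$ is a basis. Those with $0\le j<\lceil(d-1)/k\rceil$ cover all nonzero vectors. Concatenate their circuits, and give angle zero to any repeated occurrence of a string.

The remaining strings have $X$-part zero. Their rotations multiply to a diagonal unitary $\Delta$, and $\Delta\oplus\Delta^\dagger$ is a UCR of cost at most $d$. The order in which the strings occur is independent of $h$, and the total cost is at most
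\[
\Bigl(\frac dk+1\Bigr)\Bigl(\frac{kd}4+2k+2k^2\Bigr)+d\le\frac{d^2}4+6kd .
\]
For $G(h)$ alone, omit the CZ gates from the select qubit and implement $\Delta$ by Lemma~\ref{lem:known}(a).
\end{proof}

Fix this ordering. Let $H$ map $\{0,1\}^m$ to Hermitian $d\times d$ matrices, with Walsh coefficients $\hat H(s)=2^{-m}\sum_x(-1)^{s\cdot x}H(x)$. Define
\begin{equation}\label{eq:Phi}
\Phi_H(x)=\prod_{s\in\{0,1\}^m}G\bigl((-1)^{s\cdot x}\hat H(s)\bigr),
\end{equation}
with the factors in lexicographic order.

To implement a factor with $s\ne0$, write the parity $s\cdot x$ onto one select qubit using at most $m-1$ C-NOTs, apply Lemma~\ref{lem:sweep}, and undo the parity. The factor with $s=0$ needs no select qubit. Hence $\bigoplus_x\Phi_H(x)$ costs at most
\begin{equation}\label{eq:finecost}
2^m\left(d^2/4+6kd+2m\right).
\end{equation}

\subsubsection{Exact Synthesis near the Identity}
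To first order, $\Phi_H=I+iH$. The inverse function theorem therefore shows that $H\mapsto\Phi_H$ covers some neighborhood of $I$. An exponentially small neighborhood would not be enough, because the coarse stage is cheap only when $b=o(m)$. We show that the radius is inverse polynomial in $m$ and $d$, although \eqref{eq:Phi} has $2^m$ factors.

\begin{lemma}\label{lem:local}
Let $\varepsilon=1/(2d^{3/2}+10m)$. If $W:\{0,1\}^m\to\mathrm U(d)$ satisfies $\|W-I\|_*\le\varepsilon/2$, then $W=\Phi_H$ for some Hermitian-valued $H$ with $\|H\|_*\le\varepsilon$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the ball $\|H\|_*\le\varepsilon$ of Hermitian-valued functions. Fix $x$. For a binary word $w$ of length $j\le m$, write $s\succeq w$ if $s$ begins with $w$, and set
\begin{align*}
H_w&=\sum_{s\succeq w}(-1)^{s\cdot x}\hat H(s),\\
E_w&=\prod_{s\succeq w}G\bigl((-1)^{s\cdot x}\hat H(s)\bigr)-I,\\
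R_w&=E_w-iH_w .
\end{align*}
Up to sign, $H_w$ is the Walsh coefficient at $w$ of the function $y\mapsto H(y,x_{j+1},\dots,x_m)$ on $\{0,1\}^j$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_{|w|=j}\|H_w\|_F^2\le\|H\|_*^2 .
\end{equation}

We claim that for all $H,H'\in\mathcal B$ and $0\le j\le m$,
\begin{equation}\label{eq:claim}
\sum_{|w|=j}\|R_w-R'_w\|_F\le\bigl(d^{3/2}+5(m-j)\bigr)\varepsilon\delta ,
\end{equation}
where $\delta=\|H-H'\|_*$ and primes refer to $H'$. By the choice of $\varepsilon$, the right side is at most $\delta/2$. We use downward induction on $j$.

\emph{Base case $j=m$.} Here $R_w=\rho(H_w)$, where $\rho(h)=G(h)-I-ih$. Since $\|h\|_F^2=d\sum_ah_a^2$, the Cauchy--Schwarz inequality gives $\sum_a|h_a|\le\sqrt d\,\|h\|_F$. Write $G(h)=G_{<a}G_{\ge a}$, splitting the product before its $a$th factor. Then
\[
\partial\rho/\partial h_a=i\,(G_{<a}P_aG_{\ge a}-P_a).
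\]
This matrix has spectral norm at most $\sum_c|h_c|$, and hence Frobenius norm at most $d\|h\|_F$. Integrating along the segment from $h'$ to $h$ gives
\[
\|\rho(h)-\rho(h')\|_F\le\tfrac12d^{3/2}\bigl(\|h\|_F+\|h'\|_F\bigr)\|h-h'\|_F .
\]
Sum over $w$, and apply Cauchy--Schwarz together with \eqref{eq:parseval} for $H$, $H'$ and $H-H'$. This gives the bound $d^{3/2}\varepsilon\delta$.

\emph{From $j$ to $j-1$.} By \eqref{eq:parseval} and \eqref{eq:claim} at level $j$,
\begin{equation}\label{eq:E}
\Bigl(\sum_{|w|=j}\|E_w-E'_w\|_F^2\Bigr)^{1/2}\le\delta+\frac\delta2=\frac{3\delta}2 .
\end{equation}
The same inequality for the pair $(H,0)$ gives $(\sum_{|w|=j}\|E_w\|_F^2)^{1/2}\le3\varepsilon/2$, and likewise for $H'$.

For $|w|=j-1$, the lexicographic order gives $I+E_w=(I+E_{w0})(I+E_{w1})$. Thus $R_w=R_{w0}+R_{w1}+E_{w0}E_{w1}$, and
\begin{align*}
R_w-R'_w={}&(R_{w0}-R'_{w0})+(R_{w1}-R'_{w1})\\
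&+(E_{w0}-E'_{w0})E_{w1}+E'_{w0}(E_{w1}-E'_{w1}).
\end{align*}
Take Frobenius norms and sum over $w$. By submultiplicativity and Cauchy--Schwarz, the second line contributes at most $2\cdot\frac{3\delta}2\cdot\frac{3\varepsilon}2\le5\varepsilon\delta$. This proves~\eqref{eq:claim}.

\emph{Solving for $H$.} Put $\mathcal R(H)=\Phi_H-I-iH$. Since $x$ was arbitrary, the case $j=0$ of \eqref{eq:claim} says that $\mathcal R$ is $\frac12$-Lipschitz on $\mathcal B$ in the norm $\|\cdot\|_*$. Also $\mathcal R(0)=0$. Write $\Ima U=(U-U^\dagger)/(2i)$. This matrix is Hermitian, and $\|\Ima U\|_F\le\|U\|_F$. The map
\begin{equation}\label{eq:iteration}
H\longmapsto\Ima(W-I)-\Ima\mathcal R(H)
\end{equation}
therefore sends $\mathcal B$ into itself and contracts distances by a factor $\frac12$. By Banach's theorem it has a fixed point $H$, and there $\Ima\Phi_H=H+\Ima\mathcal R(H)=\Ima W$.

Both $\Phi_H(x)$ and $W(x)$ are unitaries within spectral distance $3\varepsilon/2<1$ of $I$. The eigenvalues of such a unitary $U$ have positive real part, so
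\[
U=\sqrt{I-(\Ima U)^2}+i\Ima U .
\]
Hence $\Phi_H(x)=W(x)$ for all $x$.
\end{proof}

\subsection{Unitary Synthesis}\label{sub:unitary}

The two stages combine to give an exact circuit for every multiplexor.

\begin{lemma}\label{lem:mux}
Let $m\ge2$, let $k\ge2$ be even, and put $b=\lceil\log(10d^{5/2}(2d^{3/2}+10m))\rceil$. Every multiplexor with $m$ select qubits and $k$ targets costs at most
\[
2^m\Bigl(\frac{d^2}4+\frac{108\,b\,d^2}m+6kd+2m+1\Bigr)+d^2 .
\]
\end{lemma}
\begin{proof}
Let the blocks be $V(x)$. With this $b$, Lemma~\ref{lem:coarse} gives $V'$ with $\|V-V'\|_*\le\varepsilon/2$. The function $W(x)=V(x)V'(x)^\dagger$ then satisfies the hypothesis of Lemma~\ref{lem:local}. So $V(x)=\Phi_H(x)V'(x)$ for some $H$. Add the cost in Lemma~\ref{lem:coarse} to~\eqref{eq:finecost}.
\end{proof}

Now let $U\in\mathrm U(2^n)$ with $n=m+k$. Applying Lemma~\ref{lem:known}(c) to every block of a multiplexor with $j$ select qubits gives two multiplexors with $j+1$ select qubits, and one UCR with $n-1$ select qubits. Start from $U$, where $j=0$. After $m$ rounds, $U$ is a product of $2^m$ multiplexors with $k$ targets and $2^m-1$ UCRs of cost at most $2^{n-1}$. Since $4^n=4^md^2$, Lemma~\ref{lem:mux} yields
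\begin{equation}\label{eq:explicit}
\frac{N_u(n)}{4^n}\le\frac14+\frac{108\,b}m+\frac{6k+1}d+\frac{2m+1}{d^2}+2^{-m}.
\end{equation}

For $n\ge6$, take the least even $k$ with $2^k\ge n$. Then $n\le d<4n$, $m=n-\mathcal O(\log n)$ is at least $2$, and $b=\mathcal O(\log n)$. Every term after the first in \eqref{eq:explicit} is $\mathcal O(\eta_n)$, so
\begin{equation}\label{eq:unitary}
N_u(n)\le\left(\tfrac14+\mathcal O(\eta_n)\right)4^n .
\end{equation}

\subsection{Isometry Synthesis}\label{sub:iso}

Let $N=2^n$, let $V$ be an $N\times K$ isometry, and recall that $D=2KN-K^2\ge KN$. We may assume that $n$ is large. Rounding $K$ up to a power of two would lose a constant factor, so we use two finer reductions.

\subsubsection{Many Columns}
Suppose that $K\ge N/(8n)$. Choose $\nu=2^t$ with $n^2\le\nu<2n^2$, and put $B=N/\nu$ and $\kappa=\lceil K/B\rceil$. Extend $V$ to an isometry with $\tilde K=\kappa B$ columns. View it as a $\nu\times\kappa$ array of $B\times B$ blocks $V_{ij}$. The first $t$ qubits label the block rows.

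We reduce this array to the first $\tilde K$ columns of the identity by left multiplications. The inverse circuit then implements $V$.

For $j=1,\dots,\kappa$ in turn, we clear each block $V_{ij}$ with $i>j$. A QR factorization followed by Lemma~\ref{lem:known}(c) gives
\[
\begin{bmatrix}V_{jj}\\V_{ij}\end{bmatrix}=\begin{bmatrix}A_0CF\\A_1SF\end{bmatrix}
\]
with $A_0,A_1$ unitary and $F$ a $B\times B$ matrix. Choose a qubit on which the labels of rows $i$ and $j$ differ, and apply two operations.
\begin{itemize}
\item Apply the multiplexor, selected by that qubit alone and acting on the last $n-t$ qubits, that multiplies row $j$ by $A_0^\dagger$ and row $i$ by $A_1^\dagger$. Every other block row is also multiplied by one of these two matrices, which preserves its zero blocks. By Lemma~\ref{lem:known}(b), the cost is at most $2N_u(n-t)+B$.
\item Apply $\left[\begin{smallmatrix}C&S\\-S&C\end{smallmatrix}\right]$ to block rows $j$ and $i$ only. After at most $t-1$ C-NOTs the two labels differ in one bit, and the operation is a UCR whose other angles are zero. Undoing those C-NOTs afterwards, the cost is at most $N/2+2t$.
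\end{itemize}
This clears $V_{ij}$. Blocks cleared earlier stay zero, because rows $i$ and $j$ both vanish in all earlier block columns.

The array is now block upper triangular and has orthonormal columns. It is therefore block diagonal, with unitary diagonal blocks. To remove the $j$th of them, write $V_{jj}^\dagger=Q\Delta Q^\dagger$ with $\Delta$ diagonal. Apply $Q^\dagger$ to the last $n-t$ qubits, then $\Delta$ to block row $j$ only, and then $Q$ to the last $n-t$ qubits. The middle operation is an $n$-qubit diagonal unitary, so the cost is at most $2N_u(n-t)+N$.

There are $\kappa\nu-\kappa(\kappa-1)/2$ steps in all. Since $t=\mathcal O(\log n)$ and $N/B^2=\nu^2/N=\mathcal O(\eta_n)$, each costs at most $(\frac12+\mathcal O(\eta_n))B^2$ by~\eqref{eq:unitary}. Using $K\le\tilde K\le\min(K+B,N)$, we obtain
\begin{align*}
\Ni(K,n)&\le\left(\tfrac14+\mathcal O(\eta_n)\right)(2\tilde KN-\tilde K^2+\tilde KB)\\
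&\le\left(\tfrac14+\mathcal O(\eta_n)\right)(D+3BN).
\end{align*}
Finally, $BN\le N^2/n^2\le8KN/n\le8D/n$. Hence
\begin{equation}\label{eq:iso}
\Ni(K,n)\le\left(\tfrac14+\mathcal O(\eta_n)\right)D .
\end{equation}

\subsubsection{Few Columns}
Suppose that $K<N/(8n)$. We use an unbalanced form of the reshaping in~\cite{PB}. Let $r$ be the largest integer with $4^rK\le N/n$, and put $n'=n-r$ and $K'=2^rK$. Then $n/2\le n'\le n$, and
\begin{equation}\label{eq:ratio}
\frac1{8n'}\le\frac1{4n}<\frac{K'}{2^{n'}}=\frac{4^rK}N\le\frac1n .
\end{equation}

Write a row index of $V$ as $(a,c)$, where $a$ refers to the first $n'$ qubits and $c$ to the last $r$. Rearrange $V$ as a $2^{n'}\times K'$ matrix with row index $a$ and column index $(c,j)$. Its QR factorization reads
\[
V_{(a,c),j}=\sum_{a'=0}^{K'-1}W_{a,a'}\,V'_{(a',c),j},
\]
where $W$ is a $2^{n'}\times K'$ isometry. Equivalently, $V=(W\otimes I_{2^r})V'$. It follows that $V'$ is an isometry with $4^rK$ rows and $K$ columns.

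Pad $V'$ with zero rows so that it acts on the last $q=\lceil\log K'\rceil+r$ qubits. Since $2^q<2N/n$, Lemma~\ref{lem:known}(f) implements it with $\mathcal O(KN/n)$ C-NOTs. Then apply a circuit for $W$ to the first $n'$ qubits. By~\eqref{eq:ratio}, $W$ falls under the previous case. Its cost is at most
\[
\left(\tfrac14+\mathcal O(\eta_{n'})\right)2K'2^{n'}=\left(\tfrac14+\mathcal O(\eta_n)\right)2KN .
\]
As $2KN=D+K^2\le(1+\frac1{8n})D$, the bound \eqref{eq:iso} holds in this case too.

\subsection{Gate Counts in the State Preparation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Lemma~\ref{lem:lower}. The upper bound is~\eqref{eq:iso}, which now holds for all $K$. Taking $K=2^n$ gives the statement on unitaries. Taking $K=1$ gives $D=2^{n+1}-1$, and thus
\[
\tfrac122^n-\tfrac34n-\tfrac12\le\Ns(n)\le\left(\tfrac12+\mathcal O(\eta_n)\right)2^n.\qedhere
\]
\end{proof}

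\subsection{Classical Pre-computation Analysis}

The proof is constructive. We count arithmetic operations and charge cubic time for standard matrix factorizations. For an $n$-qubit unitary, the work has three parts.
\begin{itemize}
\item The cosine--sine decompositions take $\sum_j4^j\,\mathcal O(8^{n-j})=\mathcal O(8^n)$ operations.
\item The triangular procedure of Lemma~\ref{lem:pack} takes $2^m\mathrm{poly}(n)$ operations. It is run $2^{\lceil m/2\rceil}\mathrm{poly}(n)$ times for each of the $2^m$ multiplexors.
\item One iteration of~\eqref{eq:iteration} takes $4^m\mathrm{poly}(n)$ operations per multiplexor, by direct evaluation of~\eqref{eq:Phi}.
\end{itemize}
The exact fine-stage angles are the limit of the iteration, and each iteration at least halves the distance to that limit. Since $H\mapsto\Phi_H$ is $\frac32$-Lipschitz on $\mathcal B$, a numerical accuracy $\tau\le\frac12$ for the whole circuit needs $\mathcal O(n+\log(1/\tau))$ iterations. The total is $8^n\mathrm{poly}(n)\log(1/\tau)$ operations. The C-NOT count does not depend on $\tau$.

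State preparation uses $\mathrm{poly}(n)$ unitaries on at most $n/2+\mathcal O(\log n)$ qubits. It therefore takes $2^{3n/2}\mathrm{poly}(n)\log(1/\tau)$ operations, which is the same exponential order as in~\cite{LZZ}.

\section{Single Ancilla Block Encoding}\label{sec:be}

Let $A\in\mathbb C^{2^{n-1}\times2^{n-1}}$ have rank $K\ge1$. Following~\cite{LZZ}, we start from a singular value decomposition
\[
A/\|A\|_2=W\operatorname{diag}(\sigma_0,\dots,\sigma_{K-1})V^\dagger ,
\]
where $W$ and $V$ are isometries with $K$ columns and $0<\sigma_j\le1$. Let $\tilde W$ and $\tilde V$ be any unitaries whose first $K$ columns are $W$ and $V$. Put $\theta_j=\arccos\sigma_j$ for $j<K$, and $\theta_j=\pi/2$ for $K\le j<2^{n-1}$. With the ancilla written first, define
\begin{equation}\label{eq:be}
\begin{aligned}
\Gamma&=\sum_je^{i\theta_jY}\otimes\ket j\!\bra j,\\
U_A&=(I_2\otimes\tilde W)\,\Gamma\,(I_2\otimes\tilde V^\dagger).
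\end{aligned}
\end{equation}
Since $\bra0e^{i\theta Y}\ket0=\cos\theta$, the upper-left block of $U_A$ is $A/\|A\|_2$.

\subsection{Full Rank Matrix Encoding}

We state the lower bound for every rank at once. At full rank it has the leading term found in~\cite{LZZ}.

\begin{lemma}\label{lem:belower}
Suppose that every $2^{n-1}\times2^{n-1}$ complex matrix of rank $K$ has an $(\alpha,1)$-block-encoding of cost at most $g$, where $\alpha>0$ may depend on the matrix. Then
\[
g\ge\tfrac12K(2^n-K)-\tfrac34n-\tfrac12 .
\]
\end{lemma}
\begin{proof}
These matrices form a manifold of complex dimension $K(2\cdot2^{n-1}-K)$, and so of real dimension $2K(2^n-K)$. Each is a real multiple of a block of a unitary of cost at most $g$. By Lemma~\ref{lem:count}, they lie in a finite union of smooth images of $\mathbb R^{4g+3n+2}$. Comparing Hausdorff dimensions gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
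In~\eqref{eq:be}, $\Gamma$ is a UCR with $n-1$ select qubits. By~\eqref{eq:unitary}, $U_A$ costs at most
\[
2N_u(n-1)+2^{n-1}\le\left(\tfrac18+\mathcal O(\eta_n)\right)4^n .
\]
Lemma~\ref{lem:belower} with $K=2^{n-1}$ gives the lower bound $\frac184^n-\frac34n-\frac12$.
\end{proof}

\subsection{Low Rank Matrix Encoding}

For bounded $K$, spending $2^{n-1}$ C-NOTs on $\Gamma$ would change the leading constant. We avoid this by using the fact that all but $K$ of its angles are equal.

\begin{theorem}\label{thm:rank}
For all $1\le K\le2^{n-1}$,
\[
\Nb(K,n-1)=\left(\tfrac12+\mathcal O(\eta_n)\right)K(2^n-K).
\]
\end{theorem}
\begin{proof}
Let $\ell=\lceil\log K\rceil$. Let $Q$ be the UCR on the ancilla, selected by the last $\ell$ data qubits, that applies $e^{i(\theta_j-\pi/2)Y/2}$ for $0\le j<2^\ell$. Let $\Lambda$ apply $X$ to the ancilla when all of the other $n-1-\ell$ data qubits are $0$.

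Since $XYX=-Y$, the product $Q\Lambda Q^\dagger\Lambda$ equals $Q^2$ when those qubits are all $0$, and equals $I$ otherwise. Therefore
\[
\Gamma=(e^{i\pi Y/2}\otimes I)\,Q\Lambda Q^\dagger\Lambda .
\]
By Lemma~\ref{lem:known}(a) and~(e), $\Gamma$ costs at most $4K+\mathcal O(n^2)$. Choose $\tilde W$ and $\tilde V$ in \eqref{eq:be} to have minimal cost. Then
\[
\Nb(K,n-1)\le2\Ni(K,n-1)+4K+\mathcal O(n^2).
\]
By Theorem~\ref{thm:main}, the first term is at most $(\frac12+\mathcal O(\eta_n))K(2^n-K)$. The other terms are absorbed because $K(2^n-K)\ge K2^{n-1}$. Lemma~\ref{lem:belower} gives the matching lower bound.
\end{proof}

Lemma~\ref{lem:belower} allows any $\alpha$. So with one ancilla, accepting a normalization factor larger than $\|A\|_2$ cannot lower the leading term.

\section{Conclusion}\label{sec:end}

Parameter counting gives the correct leading C-NOT count for exact synthesis. That count is $\frac122^n$ for states, $\frac144^n$ for unitaries, and $\frac184^n$ for single-ancilla block encodings. The same principle holds for isometries with any number of columns and for matrices of any rank. This closes the gaps between leading constants that were left open in~\cite{LZZ}.

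The lower-order terms remain open. Our relative excess is $\mathcal O(\log n/n)$ with a large constant, which comes mostly from the coarse stage. Enlarging the neighborhood in Lemma~\ref{lem:local} or packing phases more tightly would reduce it. We do not know whether $N_u(n)$ equals $\lceil(4^n-3n-1)/4\rceil$ for all $n$, as it does for $n\le3$~\cite{SMB,YZLX}, or whether the same leading constants can be reached with nearest-neighbor gates.

\end{document}
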